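# Generic regularity in time for the two-phase Stefan problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nondegenerate weak solutions of the two-phase Stefan problem in $\mathbb R^{n+1}$, without flatness, symmetry or monotonicity assumptions. At each point of the interface, either every blow-up of the liquid region is a half-space or one of the phases has density zero. In every dimension, points of the second kind occur only for a set of times of Hausdorff dimension zero. If the ice is close to the melting temperature, the interface is a $C^\infty$ hypersurface at all other times.

## 1. Introduction

In the two-phase Stefan problem both water and ice conduct heat. With all physical constants equal to one, the temperature $\theta$ and the liquid fraction $\chi\in[0,1]$ satisfy
$$\partial_t(\theta+\chi)=\Delta\theta,\qquad \chi=1\ \text{in }\{\theta>0\},\qquad \chi=0\ \text{in }\{\theta<0\}.\tag{1.1}$$
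By a solution we mean a locally bounded distributional solution with $\nabla\theta\in L^2_{\rm loc}$. Then $\theta$ is continuous [CE]. The *interface* $\Gamma$ is the set of points near which $\chi$ is neither a.e. $0$ nor a.e. $1$. Where $\Gamma$ is smooth, it moves into the ice with speed $|\nabla\theta^+|-|\nabla\theta^-|$.

In the one-phase case $\theta\ge0$, integration in time leads to an obstacle problem. Caffarelli [C77] proved that $\Gamma$ is then smooth except where the ice has density zero. Figalli, Ros-Oton and Serra [FRS] showed that almost every time is free of such points if $n\le3$, and Colombo [Co] reached $n=4$.

With two phases there is no obstacle problem, and the interface can move in both directions. Athanasopoulos, Caffarelli and Salsa [ACS96, ACS98] and Koch [Ko] proved smoothness of nondegenerate interfaces that are assumed Lipschitz or flat; see also [CK, FGJ]. Kriventsov and Weiss [KW] recently described the singularities of radial solutions. We know of no bound on the set of singular times of non-radial two-phase solutions, even in the plane.

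Some hypothesis is needed, since the stationary solution $\theta=x_1x_2$ has a crossing at all times. We use a version of the condition in [ACS96]. Write $Q_r(x,t)=B_r(x)\times(t-r^2,t]$. A solution is *nondegenerate* if, locally, there are $c_0,r_0>0$ with
$$\sup_{Q_r(z)}|\theta|\ge c_0r\qquad\text{for all }z\in\Gamma,\ r\le r_0.\tag{1.2}$$
Given $(x_0,t_0)\in\Gamma$, consider $\chi_r(x,t)=\chi(x_0+rx,t_0+r^2t)$. The point is *regular* if every sequence $r\to0$ has a subsequence along which $\chi_r\to\chi_{\{x\cdot\nu>0\}}$ in $L^1_{\rm loc}(\mathbb R^{n+1})$, for some unit vector $\nu$. It is *singular* if $\chi_r\to0$ or $\chi_r\to1$.

Our main result holds in all dimensions.

**Theorem 1.1.** *Let $n\ge2$ and let $(\theta,\chi)$ be a nondegenerate solution of (1.1) in an open subset of $\mathbb R^{n+1}$. Then every point of $\Gamma$ is regular or singular, and the set*
$$\mathcal S=\{t:\ (x,t)\text{ is singular for some }x\}$$
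*has Hausdorff dimension, and even packing dimension, zero.*

When the ice is only slightly undercooled, regular points are smooth.

**Theorem 1.2.** *Given $n\ge2$ and $c_0,M>0$, there is $\varepsilon>0$ with the following property. Let $(\theta,\chi)$ solve (1.1) in $B_1\times(-1,1)$, with $\{\theta=0\}=\Gamma$ and $-\varepsilon\le\theta\le M$. Assume (1.2) in $B_{3/4}\times(-\frac34,\frac34)$ with $r_0=\frac18$. Then, for all $t\in(-\frac12,\frac12)$ outside a set of Hausdorff dimension zero, the interface is an $(n-1)$-dimensional $C^\infty$ manifold in $B_{1/2}$.*

**Remark 1.3.** Here are two classes of nondegenerate solutions.

(a) *Melting solutions.* Suppose that $\chi=\chi_{\{\theta>0\}}$ and that $\theta(x+h,t)\le\theta(x,t+s)$ whenever $s\ge L|h|$. This property propagates from the data by comparison; compare [N]. If $(x_0,t_0)\in\Gamma$, then $u=\int_{t_0-Lr}^t\theta^+$ satisfies $\Delta u\ge\chi_{\{u>0\}}$ in $B_r(x_0)$. Hence
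$$\frac{r^2}{2n}\le\sup_{B_r(x_0)}u(\cdot,t_0)\le Lr\sup_{B_r(x_0)}\theta(\cdot,t_0).$$
So (1.2) holds with $c_0=1/(2nL)$, whatever the temperature of the ice.

(b) *One-phase solutions* $\theta=\partial_tu$, with $u$ as in [FRS, Co]. Here (1.2) follows from $|\nabla u|\le C\partial_tu$, which is proved by the barrier of [FRS, Proposition 3.7]. Regular points are smooth by [C77], so Theorem 1.1 extends the generic regularity theorems of [FRS, Co] to every dimension.

**Remark 1.4.** We do not prove smoothness at regular points where the two heat fluxes are comparable. There we obtain flatness in $B_r$ for a time of order $r^2$, whereas [ACS98] needs a time of order $r$. The equality of the two diffusivities is used in Lemma 3.2.

### 1.1. Ideas of the proof

The first step is to find an obstacle problem. By Caffarelli's monotonicity formula for disjointly supported subcaloric functions [C93], either a point is regular, or the product of the two fluxes is small at all nearby points and scales. In the second case (1.2) forces the same phase to dominate throughout a neighbourhood. If it is the water, the interface advances and $u=\int\theta^+dt$ solves
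$$(\Delta-\partial_t)u=(1+g)\chi_{\{u>0\}}.$$
The function $g$ is only bounded, but it vanishes to infinite order at singular points. For radial solutions, the fast decay of the ice temperature was observed in [KW].

The second step is a Sard theorem that tolerates such errors. The time estimates in [FRS, Co] rest on the inequality $|t-t'|\le C|x-x'|^2$ between singular points, which is of no use on strata of dimension above two. We follow instead Yomdin's principle [YC] that Sard's theorem is a consequence of polynomial approximation.

Fix a singular point and a small accuracy. We show that the free boundary is regular in a large backward paraboloid. In that region we compute the translates of the solution by a Picard iteration, whose iterates are polynomials in the translation parameter. The points that look singular up to the given accuracy are then trapped in a semialgebraic set of bounded complexity. Time is almost constant on each component of this set. No expansion beyond second order is needed in the lower strata.

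For Theorem 1.2 we use Caffarelli's scheme of improving approximate monotonicity [C89]. His families of subsolutions are replaced by a weighted $L^1$ estimate.

### 1.2. Structure of the paper

Section 3 contains the dichotomy and the reduction to an obstacle problem. Section 4 gives expansions at singular points, and Section 5 the polynomial approximation. Theorems 1.1 and 1.2 are proved in Sections 6 and 7.

## 2. Notation

We set $\widetilde Q_r(x,t)=B_r(x)\times(t-r^2,t+r^2)$, $H=\Delta-\partial_t$ and $\theta^\pm=\max\{\pm\theta,0\}$. The average over a set $E$ is $\operatorname{av}_E$. We write $O(r^\infty)$ for a quantity that is $O(r^N)$ for every $N$. Equation (1.1) is invariant under parabolic dilations, and under the exchange of phases $(\theta,\chi)\mapsto(-\theta,1-\chi)$.

Let $G(x,t)=(4\pi|t|)^{-n/2}e^{|x|^2/4t}$ for $t<0$, and let
$$\gamma=G(\cdot,-1)\,dy,\qquad \mathcal L_\lambda=\Delta-\tfrac y2\cdot\nabla+\tfrac\lambda2.$$
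The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\gamma)$, in which $H^1(\gamma)$ embeds compactly. Fix a cutoff $\zeta\in C_c^\infty(B_{1/4})$ equal to $1$ in $B_{1/8}$, and put $\|\phi\|_r=\|(\zeta\phi)(r\,\cdot,-r^2)\|$. A bounded subcaloric $\phi\ge0$ satisfies
$$\sup_{Q_r}\phi\le C\operatorname{av}_{Q_{2r}}\phi,\tag{2.1}$$
$$\sup_{Q_r}\phi\le C\|\phi\|_{2r}+O(r^\infty).\tag{2.2}$$
The second bound follows from the representation formula. It remains true if $(H\phi)^-$ vanishes to infinite order at the origin.

Let $\mathcal P=\{\frac12Ax\cdot x:\ A\ge0,\ \operatorname{tr}A=1\}$. Let $\mathcal P_j$ be the subset where the second largest eigenvalue of $A$ is at least $1/j$. *Half-space solutions* are the functions $\frac12(x\cdot\nu)_+^2$ with $|\nu|=1$.

We will use the following facts about obstacle problems. In them $\delta_0$ is a small dimensional constant.

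**Lemma 2.1** ([C98]). *Let $u\ge0$ solve $\Delta u=\chi_{\{u>0\}}$, with $0\in\partial\{u>0\}$.*

(a) *If $u$ is defined in $\mathbb R^n$ and has quadratic growth, then either $u\in\mathcal P$ or its blow-up at $0$ is a half-space solution.*

(b) *If $u$ is within $\delta_0$ of a half-space solution in $B_1$, then for each $\lambda<1$ it is within $C\lambda^{5/2}$ of one in $B_\lambda$.*

For solutions of
$$HU=\chi_{\{U>0\}},\qquad U\ge0,\tag{2.3}$$
call a free boundary point $z$ *$\sigma$-regular* if $U(z+\cdot)$ is within $\delta_0\sigma^2$ of a half-space solution in $\widetilde Q_\sigma$. The absolute value of the difference of two solutions of (2.3) is subcaloric.

**Lemma 2.2** ([C77, KN, CPS]). (a) *If $z$ is $\sigma$-regular, then in $\widetilde Q_{\sigma/2}(z)$ the free boundary is a smooth graph in a space direction and $U$ is smooth up to it. All derivatives obey scale-invariant bounds.*

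(b) *Let $U\le M$ solve (2.3) in $\widetilde Q_1$, with $\partial_tU>0$ in $\{U>0\}$. Then $|D^2U|+|\partial_tU|\le C$ in $\widetilde Q_{3/4}$. For each $\omega>0$ there is $c=c(n,M,\omega)>0$ such that, for all free boundary points $z\in\widetilde Q_{1/2}$ and all $r\le c$, one of the following holds:*

- *$|U(z+\cdot)-p|\le\omega r^2$ in $Q_r$ for some $p\in\mathcal P$;*
- *$z$ is $\sigma$-regular for every $\sigma\le cr$.*

The alternative in (b) follows by compactness from (a) and Lemma 2.1(a), because $\partial_tU$ has a uniform modulus of continuity at the free boundary [FRS, Section 3].

## 3. The dichotomy at interface points

Throughout, $(\theta,\chi)$ is a nondegenerate solution. The aim of this section is the following result.

**Theorem 3.1.** *Every point of $\Gamma$ is regular or singular. Up to exchanging the phases, each singular point has a neighbourhood in which $\theta^+=\partial_tu$ and $\chi=\chi_{\{u>0\}}$, where*
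$$u\ge0,\qquad Hu=(1+g(x))\chi_{\{u>0\}},\qquad 0\le g\le1.\tag{3.1}$$
*At every singular point $z$ of this neighbourhood, for small $r$,*
$$\sup_{Q_r(z)}\partial_tu\ge c_0r,\qquad \sup_{\widetilde Q_r(z)}g\chi=O(r^\infty).\tag{3.2}$$

The functions $\theta^\pm$ are continuous and caloric where positive. Hence $\mu^\pm=H\theta^\pm$ are nonnegative measures. They are supported in $\Gamma$, and $\partial_t\chi=\mu^+-\mu^-$. Define
$$h_\pm(z,r)=r^{-1}\|\theta^\pm(z+\cdot)\|_r,\qquad \Phi=h_+^2h_-^2.$$

We need the Beckner–Kenig–Pipher inequality [CS, Chapter 12]. It states that nonzero, nonnegative $w_\pm\in H^1(\gamma)$ with $w_+w_-=0$ satisfy $\Lambda_++\Lambda_-\ge1$, where $\Lambda_\pm=\|\nabla w_\pm\|^2/\|w_\pm\|^2$. Equality holds only for multiples of $(y\cdot\nu)_\pm$.

**Lemma 3.2.** *For $r\le R$ we have $\Phi(z,r)\le\Phi(z,R)+O(R^\infty)$, with an error depending only on $n$ and $\sup|\theta|$. If $z\in\Gamma$ and $\Phi(z,0^+)>0$, then $z$ is regular.*

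*Proof.* Let $z=0$ and $w_\pm=(\zeta\theta^\pm)(r\,\cdot,-r^2)$. Subcaloricity gives $\frac d{dr}\|w_\pm\|^2\ge\frac4r\|\nabla w_\pm\|^2-O(r^\infty)$. Therefore
$$\Phi'\ge\tfrac4r(\Lambda_++\Lambda_--1)\Phi-O(r^\infty),$$
and the first claim follows.

Suppose $\Phi(0,0^+)>0$ and let $r_k\to0$. There are $r_k'\in[r_k,2r_k]$ along which $\Lambda_++\Lambda_-\to1$. By compactness and the equality case, a subsequence of $w_\pm/\|w_\pm\|$ converges to multiples of $(y\cdot\nu)_\pm$. Thus $\chi_{r_k'}(\cdot,-1)\to\chi_{\{y\cdot\nu>0\}}$.

The rescaled temperatures tend to zero locally uniformly. So (1.1) shows that the weak limit of $\chi_{r'_k}(\cdot,t)$ does not depend on $t$. Since the limit is an indicator function and $0\le\chi\le1$, the convergence is strong. $\square$

**Proposition 3.3.** *There is a dimensional $\varepsilon_0>0$ such that the following holds. Let $z_0\in\Gamma$ and $\Phi(z_0,0^+)<\varepsilon^2c_0^4$, with $\varepsilon\le\varepsilon_0$. Up to exchanging the phases, in a neighbourhood of $z_0$:*

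(a) *for $z\in\Gamma$ and $r\le r_1$, where $r_1>0$ does not depend on $z$,*
$$h_+(z,r)\ge c_0/C,\qquad \sup_{Q_r(z)}\theta^+\ge c_0r,\qquad \sup_{Q_r(z)}\theta^-\le C\varepsilon c_0r;$$

(b) *$\theta^+=\partial_tu$, $\chi=\chi_{\{u>0\}}$ and $\Gamma=\partial\{u>0\}$, where $u$ solves (3.1) with $g\le C\varepsilon$;*

(c) *$|t-t'|\le C'|x-x'|$ for $(x,t),(x',t')\in\Gamma$.*

*Here $C$ is dimensional.*

*Proof.* *Step 1: one phase dominates.* By Lemma 3.2 and the continuity of $\Phi(\cdot,r)$, there is $r_1$ such that $\Phi(z,r)\le\varepsilon^2c_0^4$ for $z$ near $z_0$ and $r\le r_1$. For $z\in\Gamma$, (1.2) and (2.2) give $\max h_\pm\ge c_0/C$. Hence $\min h_\pm\le C\varepsilon c_0$.

In particular $h_+-h_-$ does not vanish, so its sign is independent of $r$. At $r=r_1$ the sign is the same as at $z_0$. We may assume it is positive, and (a) follows from (2.2) and (1.2).

*Step 2: for $z\in\Gamma$ near $z_0$,*
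$$\limsup_{r\to0}r^{-n-1}\mu^+(Q_r(z))\ge c_0/C.\tag{3.3}$$
Let $z=0$, and suppose $\mu^+(Q_r)\le\eta r^{n+1}$ for small $r$. As $\theta^+(0)=0$, the representation formula and a dyadic decomposition give
$$\int_{\{t=-r^2\}}\zeta\theta^+G=\int_{\{-r^2<t<0\}}\zeta G\,d\mu^++O(r^\infty)\le C\eta r.$$
Put $M(r)=\sup_{Q_r}\theta^+$. The maximum principle in $B_{Lr}\times(-4r^2,0]$ yields
$$M(r)\le C_L\eta r+Ce^{-cL^2}M(Lr).$$
Fix $L$ large and iterate. We obtain $\limsup M(r)/r\le C\eta$, and (a) gives (3.3).

*Step 3: comparison of the fluxes.* Let $O$ be an open subset of the neighbourhood. Suppose that $\sup_{Q_r(z)}\theta^-\le\eta r$ for all $z\in\Gamma\cap O$ and all $r\le r_O$. We claim that
$$\mu^-\le (C\eta/c_0)\,\mu^+\quad\text{in }O.\tag{3.4}$$
Testing with a cutoff gives $\mu^-(\overline{Q_r(z)})\le C\eta r^{n+1}$ for $z\in\Gamma\cap O$. The same bound holds for every small two-sided cylinder: apply it at a latest point of $\Gamma$ in the closure of the cylinder.

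By (3.3) and Vitali's lemma, a compact $E\subset\Gamma\cap O$ is covered by fixed dilates of disjoint cylinders $\widetilde Q_{r_i}(z_i)$, with $r_i$ arbitrarily small and $\mu^+(\widetilde Q_{r_i}(z_i))\ge c_0r_i^{n+1}/C$. Summing proves (3.4). It also shows that $\Gamma$ has Lebesgue measure zero.

By (a), $\mu^-\le C\varepsilon\mu^+\le\frac12\mu^+$. Thus $\mu^+\le2\partial_t\chi$, and $\chi=\chi_{\{t>T(x)\}}$ for some function $T$. Moreover $\mu^-=g(x)\,\partial_t\chi$ with $0\le g\le C\varepsilon$.

*Step 4: proof of (b).* We first show that $\Gamma$ contains no vertical segment $\{x_0\}\times[t_1,t_0]$. Otherwise (3.3) and Vitali's lemma give disjoint cylinders $Q_{r_i}(x_0,s_i)$ with $r_i\le\eta$ such that
$$\textstyle\sum r_i^2\ge c\,(t_0-t_1),\qquad \mu^+(Q_{r_i}(x_0,s_i))\ge c\,r_i^{n+1}.$$
The total $\mu^+$-mass above $B_r(x_0)$ is at most $2|B_r|$. So at most $C/r$ of the radii lie in $(r/2,r]$, and $\sum r_i^2\le C\eta$. This is absurd for small $\eta$.

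Since $\chi$ is monotone in time, it follows that $\chi=0$ near $(x_0,t_1)$ for some $t_1<t_0$. Set $u=\int_{t_1}^t\theta^+$. Integrating $H\theta^+=(1+g)\partial_t\chi$ gives $Hu=(1+g)\chi$. Clearly $\chi=1$ in $\{u>0\}$. Also $Hu=0$ a.e. in $\{u=0\}$, so $\chi=\chi_{\{u>0\}}$.

The strong maximum principle along vertical segments gives $\theta>0$ in $\{u>0\}$. It also shows that $\chi$ cannot equal $1$ a.e. near a zero of $u$. Hence $\Gamma=\partial\{u>0\}$.

*Step 5: proof of (c).* We have $\chi_{\{u>0\}}\le\Delta u\le C$ and $0\le\partial_tu\le C$. The usual growth estimates give
$$\frac{r^2}{2n}\le\sup_{B_r(x)}u(\cdot,t),\qquad \sup_{\widetilde Q_r(x,t)}u\le Cr^2\qquad\text{for }(x,t)\in\Gamma.\tag{3.5}$$
Let $t'<t$ and $r=|x-x'|$. At every time $s\in[t',t]$ the segment $[x,x']$ meets $\Gamma$. By (a) and (2.1),
$$\int_{s-4r^2}^s\int_{B_{3r}(x)}\theta^+\ge cr^{n+3}.$$
Integrating in $s$ gives $\int_{B_{3r}(x)}u(\cdot,t)\ge cr^{n+1}(t-t')$. Now (3.5) gives (c). $\square$

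Call $z\in\Gamma$ *$(\delta,r)$-flat* if $u(z+\cdot)$ is within $\delta r^2$ of a half-space solution in $\widetilde Q_r$. The next lemma is in the spirit of Blank [Bl].

**Lemma 3.4.** *For each $\delta\le\delta_0$ there is $\eta>0$ with the following property. If $z$ is $(\delta_0,r)$-flat and $g\chi+\theta^+\le\eta$ in $\widetilde Q_r(z)$, then $z$ is $(\delta,r')$-flat for all $r'\le\eta r$.*

*Proof.* As $\eta\to0$, the rescalings of $u$ converge to time-independent solutions as in Lemma 2.1(b). So, for $\lambda$ small and then $\eta$ small, $z$ is $(\delta,r')$-flat for all $r'\in[\lambda^2r,\lambda r]$. Now iterate. $\square$

*Proof of Theorem 3.1.* By Lemma 3.2 we may assume $\Phi(z_0,0^+)=0$. Then Proposition 3.3 applies for every $\varepsilon$, so $g\chi+\theta^+\to0$ at $z_0$. By (3.5), every blow-up of $u$ is a time-independent global solution $u_\infty$ as in Lemma 2.1(a). Along the same sequence, $\chi_r\to\chi_{\{u_\infty>0\}}$.

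If all blow-ups belong to $\mathcal P$, then $z_0$ is singular. Otherwise $z_0$ is $(\delta_0,r)$-flat for arbitrarily small $r$, and Lemma 3.4 shows that it is regular.

It remains to prove the second part of (3.2). At a singular point $z$ the ice has density zero. So (2.1) gives $\sup_{\widetilde Q_R(z)}\theta^-\le o(1)\sup_{\widetilde Q_{2R}(z)}\theta^-$, that is, $\sup_{\widetilde Q_R(z)}\theta^-=O(R^\infty)$.

It follows that $\Phi(z',R)=O(R^\infty)$ for $z'\in\widetilde Q_R(z)$. By Lemma 3.2 and Proposition 3.3(a), we get $h_-(z',r')=O(R^\infty)$, uniformly for $z'\in\Gamma\cap\widetilde Q_R(z)$ and $r'\le R$. Then (2.2) and (3.4) give $\mu^-\le O(R^\infty)\mu^+$ in $\widetilde Q_R(z)$.

Finally, if $(x,t)\in\widetilde Q_r(z)$ lies in the water, then $(x,T(x))\in\widetilde Q_{C\sqrt r}(z)$ by Proposition 3.3(c). Take $R=C\sqrt r$. $\square$

## 4. Pointwise expansions at singular points

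Let $u$ be as in Theorem 3.1, and let the origin be singular.

**Theorem 4.1.** *There is $p\in\mathcal P$ such that $u=p+o(r^2)$ in $Q_r$.*

(a) *If $D^2p$ has rank at least two, then for every $\eta>0$ we have $\operatorname{av}_{Q_r}\partial_tu\ge r^\eta$ for small $r$.*

(b) *If $p=\frac12x_n^2$, then $u=p+q+O(r^{3+\beta})$ in $Q_r$ for some $\beta>0$, where*
$$q=\sum_\pm(x_n)_\pm\big(a_\pm t-b_\pm(x')+c_\pm x_n^2\big).\tag{4.1}$$
*Here $x=(x',x_n)$, the $b_\pm$ are quadratic forms with $b_++b_-\ge0$, and $a_++a_->0$.*

For $g=0$, part (b) is the main expansion of [Co], which builds on [FRS]. We need it with the error $g$. Our proof uses the monotonicity formulas of [FRS] and a Łojasiewicz version of the epiperimetric inequality of [Co].

We use one fact from [Co, Section 3], adapted there from [FS]. For $2\le\lambda<3$, the solutions of $\mathcal L_\lambda f=0$ on $(0,\infty)$ with finite Gaussian energy form a line. Its nonzero elements satisfy $f(0)f'(0)>0$ if $\lambda>2$, and $f'(0)=0$ if $\lambda=2$.

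For part (a), and again in Section 5, we need the following lemma.

**Lemma 4.2.** *Given $j$ and $\lambda\in(0,\frac18)$, there is $\omega>0$ such that the following holds. Let $p\in\mathcal P_j$. Suppose that $|\phi|\le1$, that $|\phi|$ is subcaloric in $Q_1$, and that $H\phi=0$ in $Q_1\cap\{p>\omega\}$. Then there is a caloric $h$ in $Q_1$, with $|h|\le1$, such that*
$$\sup_{Q_r}|h|-\lambda^7\le\sup_{Q_r}|\phi|\le C\sup_{Q_{2r}}|h|+\lambda^7\qquad\text{for }r=\lambda,\lambda^2.$$
*Here $C$ is dimensional, and $h\ge0$ if $\phi\ge0$.*

*Proof.* Let $\omega\to0$ along a sequence. A subsequence of the functions $\phi$ converges, locally uniformly away from a subspace of codimension at least two, to a bounded caloric function. The subspace is removable. The upper bound follows from (2.1). $\square$

*Proof of Theorem 4.1.* For $p\in\mathcal P$ and $\kappa\in\{2,3\}$, set
$$v(y,s)=e^{\kappa s/2}\big(\zeta(u-p)\big)(e^{-s/2}y,-e^{-s}).$$
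In this proof $\mathcal E$ denotes any term that is $O(e^{-Ns})$ for all $N$. By (3.1) and (3.2),
$$v_s=\mathcal L_\kappa v+\mu+F,\qquad \mu=e^{(\kappa-2)s/2}\zeta\chi_{\{u=0\}},\qquad\|F\|=\mathcal E.$$
On $\{u=0\}$ we have $v=-e^{(\kappa-2)s/2}\zeta p$. Put $W(v)=\|\nabla v\|^2-\frac\kappa2\|v\|^2$ and $I=-\langle v,\mu\rangle\ge0$. Integration by parts gives, for a.e. $s$,
$$\langle v,v_s\rangle=-W-I+\mathcal E,\qquad W'=-2\|v_s\|^2-(\kappa-2)I+\mathcal E.\tag{4.2}$$

*Step 1: uniqueness of the blow-up.* Take $\kappa=2$. Along a subsequence, $v\to p'-p$ in $H^1(\gamma)$ for some $p'\in\mathcal P$. Since $W(p'-p)=0$, (4.2) gives $W\ge\mathcal E$ and then $(\|v\|^2)'\le\mathcal E$. Choosing $p=p'$ proves uniqueness.

From now on $p$ is the blow-up. The monotonicity for an arbitrary $p'\in\mathcal P$ gives
$$\|v\|^2+2\langle v,p-p'\rangle\ge\mathcal E.\tag{4.3}$$

*Step 2: proof of (a).* Let $M(r)=\sup_{Q_r}\partial_tu$ and fix a small $\lambda$. Since $M(r)\ge c_0r$, there are arbitrarily small $r$ with $M(\lambda r)\ge\lambda^{3/2}M(r)$.

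Apply Lemma 4.2 to $\partial_tu/M(r)$, rescaled to $Q_1$. As $h\ge0$, we have $|\nabla h(0)|^2\le Ch(0)$, so $\sup_{Q_{2\lambda}}h\le C(h(0)+\lambda^2)$. Hence $M(\lambda r)\le Ch(0)M(r)$, and
$$M(\lambda^2r)\ge cM(\lambda r)\ge\lambda^{\eta/2}M(\lambda r).$$
This inequality propagates to all smaller scales. Part (a) now follows from (2.1).

*Step 3: the frequency is at least three.* Let $p=\frac12x_n^2$ and $\kappa=2$. We have $H|u-p|\ge-g\chi$. By (3.2), (2.1) and (2.2), it follows that $\|v\|\ge ce^{-s/2}$.

Let $N=W/\|v\|^2$, and let $v_s^\perp$ be the component of $v_s$ orthogonal to $v$. From (4.2) and $W\ge\mathcal E$,
$$N'\le-2\frac{\|v_s^\perp\|^2}{\|v\|^2}-2\frac{I^2}{\|v\|^4}+\mathcal E.$$
So $N\to(\lambda-2)/2$ for some $\lambda\ge2$, and both quotients tend to zero along some sequence $s_k\to\infty$. A subsequence of $v(s_k)/\|v(s_k)\|$ converges weakly in $H^1(\gamma)$ to some $\bar q$ with $\|\bar q\|=1$. It satisfies $\mathcal L_\lambda\bar q=-\bar\mu$, where $\bar\mu\ge0$ is supported in $\{y_n=0\}$, and $\bar q\ge0$ on that hyperplane.

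Suppose $\lambda<3$. The function
$$f(y_n)=\int\big(\bar q(y',y_n)+\bar q(y',-y_n)\big)\,d\gamma(y')$$
solves $\mathcal L_\lambda f=0$ on $(0,\infty)$. We have $f(0)\ge0$, and $-f'(0)$ is the Gaussian mass of $\bar\mu$. The fact quoted above forces $\bar\mu=0$.

Hence $\bar q$ is a Hermite polynomial, $\lambda=2$, and $\bar q=Sy\cdot y-2\operatorname{tr}S$ for a symmetric matrix $S$. Its sign on $\{y_n=0\}$ gives $\operatorname{tr}S\le0$ and $S\ge0$ on that hyperplane. By (4.3), $S_{nn}\ge Se\cdot e$ for all unit vectors $e$. These conditions imply $S=0$, a contradiction.

Thus $\lambda\ge3$. Switching to $\kappa=3$, we obtain $W\ge\mathcal E$, and then $\|v\|\le C$ by (4.2).

*Step 4: exponential convergence.* Let $\mathcal H$ be the space of functions which, on each half-space $\{\pm y_n>0\}$, agree with a Hermite polynomial of degree three that is odd in $y_n$. Write $\mathcal L_3v=f-\mu$, where $f=v_s-F$.

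Testing with $(1+|y|^2)^2$ gives $\langle\mu,(1+|y|^2)^2\rangle\le C(1+\|f\|)$. By (4.2), $I\le C(1+\|f\|)$, so $\langle\mu,y_n^2\rangle\le Ce^{-s/2}(1+\|f\|)$. By Cauchy–Schwarz,
$$|\langle\mu,\bar q\rangle|\le Ce^{-s/4}(1+\|f\|)\|\bar q\|\qquad\text{for }\bar q\in\mathcal H.$$
The choice $\bar q=|y_n|(1-y_n^2/6)$, for which $\mathcal L_3\bar q=2\delta_{\{y_n=0\}}$, yields
$$\int_{\{y_n=0\}}v\,d\gamma\le C(\|f\|+e^{-s/4}).\tag{4.4}$$

Now let $\bar q$ be the orthogonal projection of $v$ on $\mathcal H$, and let $\varphi=v-\bar q$. We have $W(\bar q)=0$, $W(v)=-\langle f,v\rangle-I$, and $W(\varphi)=W(v)+2\langle f-\mu,\bar q\rangle$. Therefore
$$W(\varphi)+W(v)=-2\langle f,\varphi\rangle-2I-2\langle\mu,\bar q\rangle,$$
and so
$$\|\nabla\varphi\|^2+W(v)\le C\big(\|\varphi\|^2+\|f\|^2+e^{-s/4}\big).\tag{4.5}$$

We claim that $\|\varphi\|^2\le C(\|f\|^2+e^{-s/4})$ for large $s$. If not, (4.5) and $W(v)\ge\mathcal E$ show that $\varphi/\|\varphi\|$ converges along a sequence, weakly in $H^1(\gamma)$, to a unit vector orthogonal to $\mathcal H$. The limit solves $\mathcal L_3\varphi=0$ off $\{y_n=0\}$. It vanishes on $\{y_n=0\}$ by (4.4), since $\varphi=v\ge0$ there. So it lies in $\mathcal H$, which is absurd.

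Consequently $W\le C\|v_s\|^2+Ce^{-s/4}$. By (4.2), both $W$ and $\int_s^{s+1}\|v_s\|^2$ decay exponentially. Hence $v$ converges exponentially fast to an element of $\mathcal H$ whose image under $\mathcal L_3$ is nonpositive.

Its parabolically $3$-homogeneous extension $q$ has the form (4.1). The inequality $Hq\le0$ gives $b_++b_-\ge0$. We have shown that $\|u-p-q\|_r\le Cr^{3+\beta}$ for some $\beta\in(0,1)$.

*Step 5: uniform bounds.* Since $p+q-u\le0$ on $\{x_n=0\}$, we have $H(p+q-u)_+\ge-g\chi$.

In the other direction, $p+q\ge-C(|x|^2+|t|)^2$. Let $\Psi$ be the caloric extension of $C'(|x|^4+r^4)$ from the time $-4r^2$, with $C'$ large. Then $u-p-q-\Psi\le0$ on $\{u=0\}$, so its positive part is subcaloric.

Applying (2.2) to both functions gives $|u-p-q|\le Cr^{3+\beta}$ in $Q_r$. Finally, $\operatorname{av}_{Q_r}\partial_tu\ge cr$ by (3.2) and (2.1), which implies $a_++a_->0$. $\square$

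## 5. Polynomial approximation near singular points

Fix $\beta\in(0,\frac12]$ and integers
$$A_0=\lceil100/\beta\rceil,\qquad A=10A_0,\qquad B\ge A.$$
Let $u$ be as in Theorem 3.1. Let $K$ be a relatively compact set of singular points which is *uniform* in the following sense. There is $\kappa\in\{2,3\}$ such that, for all $z=(x,t)\in K$ and all $r\le r_K$,
$$\sup_{\widetilde Q_r(z)}g\chi\le r^{20B},\qquad \operatorname{av}_{Q_r(z)}\partial_tu\ge r^{\kappa-2+1/B},\tag{5.1}$$
and in addition:

- If $\kappa=2$, then $|u(z+\cdot)-p|\le\omega r^2$ in $Q_r$, for one fixed $p\in\mathcal P_j$. Here $\omega=\omega(n,j,B)$ is small. We set $R_z=\mathrm{Id}$ and $q_z=0$.
- If $\kappa=3$, then $|u(x+R_z\cdot,t+\cdot)-\frac12x_n^2-q_z|\le r^{3+\beta}$ in $Q_r$. Here $R_z\in O(n)$, and $q_z$ is as in (4.1), with coefficients at most $M$ and $a_++a_-\ge1/M$.

A *cluster* is a subset of $K$ on which $(z,R_z,q_z)$ varies by at most $\rho^A$. In this section constants may depend on $K$ and $B$, but not on $\rho$ or on the cluster, and $\rho$ is small. We put $\varepsilon=\rho^B$.

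**Theorem 5.1.** *The times of a cluster are covered by $C$ intervals of length $C\varepsilon^{1/4}$.*

Fix a cluster. We may assume that it contains the origin and that $R_0=\mathrm{Id}$. Let $U$ solve (2.3) in $\widetilde Q_\rho$, with $U=u$ on the parabolic boundary. By comparison,
$$0\le U-u\le\rho^{20B}.$$
The comparison and strong maximum principles give $\partial_tU>0$ in $\{U>0\}$. Thus Lemma 2.2(b) applies after rescaling. Also, $U$ inherits the expansions above and the lower bound in (5.1), up to a factor $2$, at all scales $r\in[\rho^{4B},\rho^2]$.

Consider parameters $\xi=(x,t,R)$ within distance $\rho^A$ of $(0,0,\mathrm{Id})$, where $R\in O(n)$ and $R=\mathrm{Id}$ if $\kappa=2$. Set $U_\xi=U(x+R\,\cdot,t+\cdot)$. We say that $\xi$ is *$\delta$-close down to $r_1$* if
$$\sup_{Q_r}|U_\xi-U|\le\delta r^\kappa\qquad\text{for all }r\in[r_1,\rho^2].$$
Since $|U_\xi-U|\le C\rho^A$, every $\xi$ is $\rho^{105}$-close down to $\rho^{A/8}$.

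### 5.1. Regularity before the singular time

The first lemma is a three-annulus argument in the sense of Simon [Si].

**Lemma 5.2.** *Let $\kappa=2$, $|z|\le\rho^3$ and $r_*\ge\rho^{4B}$. Suppose that, for each $r\in[r_*,\rho^2]$, the function $U(z+\cdot)$ is within $2\omega r^2$ of some element of $\mathcal P$ in $Q_r$. Then, for these $r$,*
$$m(r):=\sup_{Q_r}|U(z+\cdot)-U|\le C\rho^{-8}|z|\,r^2+Cr_*^{1/2}r^{3/2}.$$

*Proof.* Fix $\lambda=\lambda(n,B)$ small. Let $r_i=\lambda^i\rho^2$ and $m_i=m(r_i)$. Call $i$ *slow* if $m_{i+1}\ge\lambda^{2-1/B}m_i$.

In $Q_{r_i}$ the difference is within $4\omega r_i^2$ of a quadratic form. So $m_{i+1}\le\lambda^2m_i+8\omega r_i^2$, and a slow index satisfies $m_i\le C_\lambda\omega r_i^2$. Both solutions are then positive where $p>C_\lambda\omega r_i^2$. If $\omega$ is small, Lemma 4.2 applies to the normalized difference.

Put $X=|h(0)|+\lambda|\nabla h(0)|$. Taylor's formula gives
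$$m_{i+1}\le C(X+\lambda^2)m_i,\qquad m_{i+2}\ge(\lambda X-C\lambda^4)m_i.$$
As $i$ is slow, $X\ge c\lambda^{2-1/B}$. Hence $m_{i+2}\ge c\lambda m_{i+1}\ge\lambda^{3/2}m_{i+1}$, and $i+1$ is slow too.

Up to the first slow index we have $m_i\le C|z|(r_i/\rho^2)^{2-1/B}\le C\rho^{-8}|z|r_i^2$. After it, comparison with the last scale gives $m_i\le C(r_i/r_*)^{3/2}r_*^2$. $\square$

It follows that
$$(z,R_z)\ \text{ is }\rho^{105}\text{-close down to }\varepsilon\text{, for every }z\text{ in the cluster.}\tag{5.2}$$
For $\kappa=2$, use Lemma 5.2 with $r_*=\rho^{4B}$. For $\kappa=3$, subtract the two expansions at scales $r\le\rho^{A/8}$.

Define
$$D(a,r)=\big\{(x,t):\ -a\rho^{2A_0}\le t\le-r^2,\ \ |x|\le a\sqrt{-t}/\rho\big\},\qquad\sigma(t)=\rho^{40}\sqrt{-t}.$$
When $\kappa=3$, write $\alpha_\pm=b_\pm(x')-a_\pm t$ for the coefficients of $q_0$, and put $d=x_n-\frac12(\alpha_+-\alpha_-)$.

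**Lemma 5.3.** *Let $\xi$ be $\rho^{100}$-close down to $r_1\ge\varepsilon$. The following holds in $D(2,\rho r_1/2)$.*

(a) *If $\kappa=2$, every free boundary point $(x,t)$ of $U_\xi$ is $\sigma(t)$-regular.*

(b) *If $\kappa=3$, then $U_\xi=0$ on $\{d=0\}$. The functions $U_\xi^\pm=U_\xi\chi_{\{\pm d>0\}}$ solve (2.3), and their free boundary points are $\sigma(t)$-regular.*

*Proof.* (a) Suppose that $z_1=(x_1,-\ell^2)$ is not $\sigma$-regular, where $\sigma=\rho^{40}\ell$. By Lemma 2.2(b), Lemma 5.2 applies to $z=\xi+z_1$ with $r_*=C\sigma$. Together with the closeness of $\xi$, it gives
$$|U(z_1+\cdot)-U|\le C\rho^{15}\ell^2\qquad\text{in }Q_{\ell\rho^{-3}}.\tag{5.3}$$

Let $\psi=x_1\cdot\nabla U-\ell^2\partial_tU$ and $S(r)=\sup_{Q_r}|\psi|$. Then $|\psi|$ is subcaloric, and
$$U(z_1+\cdot)-U=\int_0^1\psi(\cdot+sz_1)\,ds.$$
In $Q_{\rho^8\ell}$ we have $|x_1\cdot\nabla U|\le C\rho^7\ell^2$, while $\sup\partial_tU\ge c\rho^2$ by (5.1). Hence $S(\ell\rho^{-2})\ge c\rho^2\ell^2$. On the other hand, $S(\ell\rho^{-3})\le C\rho^{-4}\ell^2$. So some $r\in[\ell\rho^{-2},\ell\rho^{-3}]$ satisfies $S(r)\le8^7S(r/8)$.

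By (2.1), $|\psi|\ge cS(r)$ at some point of $Q_{r/4}\cap\{p\ge c_jr^2\}$, where $c_j$ depends only on $n$ and $j$. If $\omega\ll c_j$, then $\psi$ is caloric in a cylinder of size comparable to $r$ at that point. The parabolic size of $z_1$ is at most $C\rho r$. By interior estimates, the integral above has modulus at least $c\rho^2\ell^2$ there. This contradicts (5.3).

(b) We use a barrier, as in [FRS]. Let $(x_1,t_1)$ lie on $\{d=0\}$, with $t_1=-\ell^2$. In $\widetilde Q_{\ell/2}(x_1,t_1)$ we have
$$|U_\xi-\tfrac12x_n^2-q_0|\le\rho\ell^3,\qquad \alpha_++\alpha_-\ge\frac{\ell^2}{2M},\qquad |\alpha_\pm|\le C\ell^2\rho^{-2}.$$
Completing the square gives
$$U_\xi\le\tfrac12d^2-\frac{\ell^2}{4M}|d|+4M|d|^3+2\rho\ell^3.$$
Let $\ell'=c\ell$. On the set $\{|x'-x_1'|<\ell',\ |d|<\ell',\ t_1-\ell'^2<t\le t_1\}$ consider
$$\Psi=\tfrac12(1-k)d^2+\tfrac k{4n}\big(|x'-x_1'|^2+t_1-t\big),\qquad k=C_1\ell'.$$
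Since $H(d^2/2)\le1+C\ell'$, we have $H\Psi\le1$ for $C_1$ large. Next choose $c$ so small that $\frac k2d^2+4M|d|^3\le\frac{\ell^2}{8M}|d|$. Then $U_\xi\le\Psi$ on the parabolic boundary, for small $\rho$. By comparison, $U_\xi(x_1,t_1)=0$.

Thus $U_\xi^\pm$ are solutions. They differ from $\frac12(x_n)_\pm^2$ by at most $C\rho^{-3}\ell^3\ll\sigma^2$, so their free boundary points are $\sigma$-regular. $\square$

### 5.2. The Picard iteration

If $\kappa=3$, the construction below is carried out separately for the two signs, and we omit the superscript $\pm$.

Let $\Omega=\{U>0\}$, and let $\xi$ be $\rho^{100}$-close down to $r_1\ge\varepsilon$. In $D(2,\rho r_1/2)$ we have $|U_\xi-U|\le C\rho^{17}\sigma^2$. By Lemma 5.3, the two free boundaries are therefore smooth graphs at scale $\sigma$, at distance at most $C\rho^8\sigma$ from each other.

Extend $U_\xi$ smoothly from its positivity set to a function $\widehat U_\xi$, with scale-invariant bounds. Set
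$$W_\xi=\widehat U_\xi-U\quad\text{on }\overline\Omega.$$
Along lines normal to $\partial\Omega$, both extended functions are uniformly convex and have minimum zero. Hence the local suprema of $|W_\xi|$ and $|U_\xi-U|$ are comparable.

**Proposition 5.4.** *There is a polynomial $P$ in $\xi$, of degree at most $C$, whose coefficients are bounded functions on $\overline\Omega\cap D(\frac12,\rho\varepsilon)$, with the following property. If $\xi$ is $\rho^{100}$-close down to $r_1\ge\varepsilon$, then*
$$|P(\xi)-W_\xi|\le\varepsilon^4\qquad\text{in }\overline\Omega\cap D(\tfrac12,\rho r_1).$$

*Proof.* Write $W=W_\xi$, $k=5B$, and
$$[F]_m=\sum_{|\alpha|+2l\le m}\sigma^{|\alpha|+2l}|\partial_x^\alpha\partial_t^lF|.$$
For functions on $\partial\Omega$ we use derivatives in graph coordinates. Only boundedly many values of $m$ will occur.

*Step 1: an equation on the fixed domain.* By interpolation, $[W]_m\le\rho^4\sigma^2$. The function $H\widehat U_\xi-1$ vanishes to infinite order on the free boundary of $U_\xi$. Hence $[HW]_m\le\varepsilon^{10}$ in $\Omega$.

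Fix $(x,t)\in\partial\Omega$, with spatial normal $\nu$, and let $F_0(s)=\widehat U(x+s\nu,t)$. For small $w=(w_1,\dots,w_k)$ put
$$\mathcal M(w)=-\min_s\Big(F_0(s)+\sum_{l=1}^kw_ls^l/l!\Big),$$
where the minimum is taken near $s=0$. This is a smooth function that vanishes to second order at $w=0$. Let $\mathcal N(W)$ be its Taylor polynomial of degree $k$, evaluated at $w_l=\partial_\nu^lW(x,t)$.

The minimum of $\widehat U_\xi(x+s\nu,t)$ is zero, and it is attained at $|s|\le C\rho^8\sigma$. So $|W-\mathcal N(W)|\le C\rho^{4k}\sigma^2$. By interpolation,
$$[W-\mathcal N(W)]_m\le C\varepsilon^{10}\qquad\text{on }\partial\Omega.\tag{5.4}$$
The polynomial $\mathcal N$ has no constant or linear term, and its coefficients obey scale-invariant bounds. Thus $[\mathcal N(W)]_m\le C\rho^8\sigma^2$, and
$$[\mathcal N(V)-\mathcal N(W)]_m\le C\rho^2[V-W]_{m+k}\qquad\text{if }[V-W]_{m+k}\le\rho^2\sigma^2.\tag{5.5}$$

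*Step 2: definition of the iterates.* At times $t\le-\frac12\rho^{2A_0}$ we have $\rho^A\le\rho^2\sigma^2$. There $W$ differs by at most $C\varepsilon^{10}$ from the Taylor polynomial $T(\xi)$, of degree $k$, of $\xi\mapsto\widehat U(x+R\,\cdot,t+\cdot)-U$.

Let $a_i=1-i/(8B)$ for $0\le i\le4B$. Let $\eta_i(t)$ be a cutoff, with scale-invariant bounds, that equals $1$ where $\rho^2\sigma^2\ge4\rho^i$ and $0$ where $\rho^2\sigma^2\le\rho^i$.

Put $P_0=0$. Let $P_{i+1}$ be the Perron solution of the heat equation in $\Omega\cap D(a_i,\rho\varepsilon)$ with the following data:

- $\eta_i\mathcal N(P_i)$ on $\partial\Omega$;
- $T(\xi)$ on the initial time slice;
- $0$ on the lateral boundary of $D(a_i,\rho\varepsilon)$.

The Perron solution is linear in the data, so each $P_i$ is a polynomial in $\xi$ of bounded degree.

*Step 3: convergence.* Let $m_i=(4B-i)(k+2)$. We show by induction that
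$$[P_i-W]_{m_i}\le\rho^i\qquad\text{in }\overline\Omega\cap D(a_i,\rho r_1).$$
This is clear for $i=0$. Assume it for $i$.

On the support of $\eta_i$, (5.5) applies with $V=P_i$. Where $\eta_i\ne1$, we have $[\mathcal N(W)]_m\le C\rho^{i+6}$. With (5.4), this gives
$$[P_{i+1}-W]_{m_i-k}\le C\rho^{i+2}\qquad\text{on }\partial\Omega.$$
The initial error and $HW$ are $O(\varepsilon^{10})$.

On the lateral boundary we only know that $|W|\le1$. This error is dominated by the supercaloric function
$$|t|^{-n-1}\exp\Big(\sqrt{1+|x|^2/|t|}-a_i/\rho\Big),$$
which is at most $\varepsilon^{10}$ in $D(\frac12(a_i+a_{i+1}),\rho\varepsilon)$.

The maximum principle and Schauder estimates in backward cylinders of size $\sigma$ now give $[P_{i+1}-W]_{m_{i+1}}\le C\rho^{i+2}\le\rho^{i+1}$. Only data at times $t\le-\rho^2r_1^2$ were used. Take $P=P_{4B}$. $\square$

### 5.3. Proof of Theorem 5.1

We use the following property of semialgebraic sets [YC, Chapter 4]. Suppose a subset of the unit ball of $\mathbb R^m$ is defined by boundedly many polynomial equations and inequalities of bounded degree. Then it has boundedly many connected components, and two points of a component are joined inside it by a curve of bounded length. The bounds do not depend on the coefficients.

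*Step 1: a semialgebraic set containing the cluster.* On the span of the coefficients of $P$ consider the seminorm
$$|F|_*=\sup_{\overline\Omega\cap D(1/2,\rho\varepsilon)}|t|^{-\kappa/2}|F|.$$
If $\kappa=3$ we take the maximum over the two signs. The span has bounded dimension. By John's theorem there is a nonnegative quadratic form $\mathcal Q$ with $\mathcal Q\le|\cdot|_*^2\le C\mathcal Q$. Define
$$Z=\{\xi:\ \mathcal Q(P(\xi))\le\rho^{202}\}.$$
This is a semialgebraic set of bounded complexity. By (5.2) and Proposition 5.4, it contains $(z,R_z)$ for every $z$ in the cluster.

*Step 2: every $\xi\in Z$ is $\rho^{100}$-close down to $\varepsilon$.* This holds down to $\rho^{A/8}$. Suppose it holds down to some $r_1\in[\varepsilon,\rho^{A/8}]$, and let $r\in[r_1/2,r_1]$. Proposition 5.4 gives
$$|U_\xi-U|\le C\rho^{101}r^\kappa\qquad\text{on }B_{r/(4\rho)}\times\{-4r^2\}.$$
Since $|U_\xi-U|$ is bounded and subcaloric,
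$$\sup_{Q_r}|U_\xi-U|\le C\rho^{101}r^\kappa+Ce^{-c/\rho^2}\le\rho^{100}r^\kappa.$$
So closeness holds down to $r_1/2$, and we iterate.

*Step 3: time is almost constant on components.* We claim that if $\xi,\xi'\in Z$ have times $t$ and $t'=t-\varepsilon^2$, then their spatial components satisfy $|x-x'|>\varepsilon^{7/4}$.

Let $J(x,t)=\operatorname{av}_{B_\varepsilon(x)}U(\cdot,t)$. By Step 2, up to errors $C\rho^{100}\varepsilon^\kappa$,
$$J(x',t')=J(0,0),\qquad J(x,t')=J(0,-\varepsilon^2).$$
By (5.1), $J(0,0)-J(0,-\varepsilon^2)\ge\frac12\rho\varepsilon^\kappa$.

In $Q_{2\varepsilon}$ the function $U_\xi$ is within $C\varepsilon^\kappa$ of an even function of the space variable. Hence $|\nabla J(x,t')|\le C\varepsilon^{\kappa-1}$. Also $|D^2J|\le C$. If $|x-x'|\le\varepsilon^{7/4}$, we obtain
$$\tfrac12\rho\varepsilon^\kappa\le C\big(\rho^{100}\varepsilon^\kappa+\varepsilon^{\kappa+3/4}+\varepsilon^{7/2}\big),$$
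which is false for small $\rho$. This proves the claim.

So along a curve in $Z$, each change of time by $\varepsilon^2$ uses up length at least $\varepsilon^{7/4}$. The oscillation of time on a component of $Z$ is therefore at most $C\varepsilon^{1/4}$. $\square$

## 6. Proof of Theorem 1.1

The dichotomy is part of Theorem 3.1. The singular set is covered by countably many of the neighbourhoods given there, so we work in one of them.

For $l\ge2$, let $\Sigma_l$ be the set of singular points at which either Theorem 4.1(a) holds, or Theorem 4.1(b) holds with an exponent larger than $\beta=1/l$. These sets exhaust the singular set. Fix $l$, which fixes $A$, and let $B\ge A$ be arbitrary.

By (3.2) and Theorem 4.1, $\Sigma_l$ is a countable union of uniform sets $K$. To see this, split according to the rank of the blow-up, the integer $j$, a finite $\frac\omega2$-net of $\mathcal P_j$, the constant $M$ and the radius $r_K$.

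The triples $(z,R_z,q_z)$, for $z\in K$, lie in a bounded subset of a space of some dimension $m=m(n)$. So $K$ is a union of $C\rho^{-mA}$ clusters. By Theorem 5.1, for every small $\rho$ the times of $K$ are covered by $C\rho^{-mA}$ intervals of length $C\rho^{B/4}$. Their upper box dimension is thus at most $4mA/B$.

Hence the times of $\Sigma_l$ have packing dimension at most $4mA/B$. Let $B\to\infty$ and take the union over $l$. $\square$

## 7. Proof of Theorem 1.2

The theorem follows from a local statement, whose proof occupies most of this section.

**Proposition 7.1.** *There is a dimensional $\varepsilon_1>0$ such that the following holds. Suppose that $\{\theta=0\}=\Gamma$, that $z_0$ is regular, and that $\Phi(z_0,0^+)<\varepsilon_1^2c_0^4$. Then, near $z_0$, $\Gamma$ is a $C^\infty$ graph in a space direction.*

We recall two known results. First, any two solutions of (1.1) satisfy Kato's inequality [Ca]:
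$$\partial_tE\le\Delta D,\qquad E=(\theta+\chi-\theta'-\chi')_+,\qquad D=(\theta-\theta')_+.\tag{7.1}$$
Second, suppose that $\Gamma=\{\theta=0\}$ is a graph $x_n=f(x',t)$ with $f$ Lipschitz, and that $\operatorname{av}_{B_r(x)}|\theta(\cdot,t)|\ge cr$ for $(x,t)\in\Gamma$ and small $r$. Then $f\in C^\infty$ [ACS96, Ko]. These papers treat viscosity solutions, which include ours [KP].

*Proof of Proposition 7.1.* Let $z_0=0$ and apply Proposition 3.3. Below, $\delta$ denotes quantities that are as small as we wish if $\varepsilon_1$ is small. All points lie in a small neighbourhood of the origin.

*Step 1: flatness at all points and scales.* Since the origin is regular and $g\le C\varepsilon_1$, compactness shows that it is $(\delta_0/2,r)$-flat for some small $r$. By continuity and Lemma 3.4, all $z\in\Gamma$ are $(\delta,r)$-flat at all small scales. In particular, in $\widetilde Q_r(z)$ the two phases are separated by a strip of width $\delta r$, with some normal $\nu=\nu(z,r)$ pointing into the water.

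We claim that, with $a_\pm=a_\pm(z,r)=r^{-1}\sup_{Q_r(z)}\theta^\pm$,
$$|\theta^\pm(z+\cdot)-a_\pm(x\cdot\nu)_\pm|\le\delta a_\pm r\qquad\text{in }Q_r.\tag{7.2}$$
Fix a small $\lambda$ and let $M(r)=ra_\pm(z,r)$. By barriers, the rescaling of $\theta^\pm/M(r)$ is uniformly close to a nonnegative caloric function in a half-cylinder that vanishes on the flat side. Such a function equals $a(x\cdot\nu)_\pm+O(\varrho^2)$ in $Q_\varrho$.

So if $M(\lambda r)>\lambda^{3/2}M(r)$, the same inequality holds with $\lambda r$ in place of $r$. Moreover (7.2) then holds, with error $C\lambda^{1/2}$, at all scales in $[\lambda^2r,\lambda r]$.

In the same way, Hopf's lemma shows that the infimum of $\theta^\pm(z+\cdot)$ on $Q_r\cap\{\pm x\cdot\nu\ge r/4\}$ loses at most a factor $\lambda^{5/4}$ from $r$ to $\lambda r$. Since $\theta\ne0$ off $\Gamma$, we get $M(r)\ge cr^{5/4}$ at the origin. Hence $M(\lambda r)>\lambda^{3/2}M(r)$ at some small scale, first at the origin and then at all nearby points. This proves (7.2).

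By (7.2), the slopes $a_\pm$ change by a factor $1+O(\delta)$, and $\nu$ changes by $O(\delta)$, from one dyadic scale to the next. By Proposition 3.3(a), $a_+\ge c_0$ and $a_-\le a_+/2$.

*Step 2: a time window.* Fix $r$ small, with $\nu(0,r)=e_n$. Let $\Gamma_t$ be the interface at time $t$. Let $t_1\in[-Cr,0)$ be a time at which $\operatorname{dist}(0,\Gamma_{t_1})=r/4$; it exists by Proposition 3.3(c).

The liquid regions are nested, and they are flat at scales much larger than $r$. So $\nu(z,r)$ is as close to $e_n$ as we wish for all $z\in\Gamma\cap(B_{2r}\times[t_1,r^2])$.

Put
$$a^\pm(t)=r^{-1}\sup_{B_r}\theta^\pm(\cdot,t),\qquad s(t)=r^{-1}\int_{t_1}^ta^+.$$
Testing (1.1) with a bump function supported in $B_{r/4}$ gives $s(0)\ge c$. By (3.5), $s(r^2)\le C$.

Let $d_0$ be small, and let $d_{i+1}=d_i^2$. We use decreasing cylinders $\mathcal C_i$, starting from $B_r\times(t_1,r^2)$. From $\mathcal C_i$ to $\mathcal C_{i+1}$ we remove $Cd_i^{1/8}r$ from the radius, $Cd_i^{1/8}$ from the initial value of $s$, and $Cd_i^{1/8}r^2$ from the final time. Their intersection is a neighbourhood of the origin.

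Let $\mathcal K_i$ be the set of vectors $\xi=(e,\tau)$ with $|e-e_n|\le\frac14+\sum_{l\ge i}d_l$ and $|\tau|\le d_0^2r$. For a large dimensional $m$, we prove by induction that
$$\partial_\xi\theta\ge d_i^m\,a^\pm(t)\quad\text{in }\mathcal C_i\cap\{\pm\theta>0,\ \operatorname{dist}(x,\Gamma_t)\ge d_ir\},\qquad\xi\in\mathcal K_i.\tag{7.3}$$
For $i=0$ this follows from (7.2) and interior estimates, if $\delta$ is small in terms of $d_0$.

Assume (7.3). Write $d=d_i$ and $h=d^{2m+10}r$, and let $(\theta',\chi')$ be the translate of $(\theta,\chi)$ by $h\xi$, so that $\theta'=\theta(\cdot+h\xi)$. Each of the next three steps holds in a slightly smaller cylinder than the one before.

*Step 3: $E$ is exponentially small.* By (7.3), $E$ and $D$ vanish outside the strip $\{\operatorname{dist}(x,\Gamma_t)\le2dr\}$. Let $\psi$ be the spatial convolution of $\theta+\chi$ with a radial mollifier $\phi_\varrho$. Here $\varrho=Ldr$, with $L$ a large dimensional constant. In the strip, Step 1 gives
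$$\tfrac14\le\psi\le\tfrac34,\qquad c\le\varrho|\nabla\psi|\le C,\qquad\varrho^2|D^2\psi|\le C.$$
By (1.1) and (7.2), in the strip we also have
$$\partial_t\psi=\theta*\Delta\phi_\varrho\ge c\,a_+(z,\varrho)/\varrho\ge c\,d^{-3/4}s'(t),$$
where $z$ is a nearest point of $\Gamma_t$.

For a given centre $\bar x$, consider
$$\eta=\big(e^{C_1}-e^{C_1\psi}\big)\exp\Big(-\sqrt{1+|x-\bar x|^2/(C_2\varrho)^2}\Big).$$
Choose $C_1$ large, and then $C_2$ large. In the strip we get $\eta>0$, $\Delta\eta\le0$, and $\partial_t\eta\le-cd^{-3/4}s'(t)\eta$.

Test (7.1) with $\eta$, cut off at distance $d^{1/8}r$ from $\bar x$. We have $\iint D\le Cr^{n+2}$, so the cutoff contributes at most $r^n\exp(-cd^{-7/8})$. Once $s$ has increased by $d^{1/8}$, we obtain
$$\int_{B_\varrho(\bar x)}E(\cdot,t)\le r^n\exp(-d^{-1/2}).\tag{7.4}$$

*Step 4: monotonicity of the interface.* We claim that, for $\xi\in\mathcal K_{i+1}$,
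$$\overline{\{\theta>0\}}+h\xi\subset\{\theta>0\}.\tag{7.5}$$
Suppose that this fails at $(x,t)$. By flatness at scale $dh$, there is a ball of water of radius $cdh$ within $dh/2$ of $x$, at time $t$. Likewise there is a ball of ice of the same radius within $dh/2$ of $x+he$, at time $t+h\tau$. Both persist for a short time.

Changing $e$ by at most $d$, we find $\xi\in\mathcal K_i$ for which $E\ge1$ on a ball of radius $cdh$. This contradicts (7.4).

*Step 5: closing the induction.* By (7.5), the functions $(\theta^+-\theta'^+)_+$ and $(\theta'^--\theta^-)_+$ are subcaloric. They are supported in the strip, which fills a small fraction of any cylinder of radius $Ldr$. Iterating (2.1) up to radius $d^{1/4}r$ gives
$$\theta'-\theta\ge-r\,a^\pm(t)\exp(-d^{-1/2})\qquad\text{in }\{\pm\theta>0\}.$$

Take a point whose distance from $\Gamma_t$ is between $d^2r$ and $dr$. By flatness, a Harnack chain of $C|\log d|$ cylinders joins it to an earlier point, in the same phase, at distance about $2dr$ from the interface. At that point $\theta'-\theta\ge c\,hd^ma^\pm$ by (7.3). Hence, at our point,
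$$\theta'-\theta\ge hd^{m+C_3}a^\pm,$$
with $C_3$ dimensional.

Interior estimates give $|\theta'-\theta-h\partial_\xi\theta|\le Ch^2d^{-7}a^\pm/r$. If $m\ge C_3+1$, we conclude that $\partial_\xi\theta\ge d^{2m}a^\pm$. This is (7.3) for $i+1$.

*Step 6: conclusion.* Near the origin, (7.5) holds for a sequence $h\to0$, for all $|e-e_n|\le\frac14$ and $|\tau|\le d_0^2r$. Hence $\Gamma$ is a Lipschitz graph in the direction $e_n$. The nondegeneracy of averages follows from (7.2) and $a_+\ge c_0$. By [ACS96, Ko], the graph is smooth. $\square$

*Proof of Theorem 1.2.* Let $z\in\Gamma\cap(B_{1/2}\times(-\frac12,\frac12))$. By Lemma 3.2,
$$\Phi(z,0^+)\le CM^2\varepsilon^2R^{-4}+O(R^\infty),$$
where the error depends only on $n$ and $M$. Choosing first $R$ and then $\varepsilon$, we get $\Phi(z,0^+)<\varepsilon_1^2c_0^4$.

By Proposition 7.1, $\Gamma$ is a smooth graph near each of its regular points. By Theorem 1.1, all of its points are regular outside a set of times of Hausdorff dimension zero. $\square$
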